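\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lc}{\vartriangleleft}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Optimal concavity for symmetric convex sets]{Optimal concavity, small balls and isoperimetry for the Gaussian measure of symmetric convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal dimension-independent form of the Gardner--Zvavitch inequality: if the Gaussian measure of a symmetric convex set in $\RR^n$ is written as $(\rho e^{(1-\rho^2)/2})^n$ with $\rho\in[0,1]$, then $\rho$ is concave under Minkowski addition. Together with Ehrhard's inequality, this gives Livshyts's symmetric Ehrhard conjecture up to a factor $1+o(1)$ as $n\to\infty$, uniformly in the measure. The same function gives a sharp small ball estimate, with the exponent conjectured by Lata{\l}a and Oleszkiewicz. Finally, in every dimension $n\ge3$, balls are the only minimizers of Gaussian perimeter among symmetric convex sets of a given measure at most $1/3$.
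\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\gamma$ be the standard Gaussian measure on $\RR^n$. On convex sets that are symmetric (meaning $K=-K$), this measure is more concave than Pr\'ekopa's theorem predicts. Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} proved the (B) inequality, which says that $t\mapsto\gamma(e^tK)$ is log-concave. Answering a question of Gardner and Zvavitch \cite{GZ}, Eskenazis and Moschidis \cite{EM} proved that
\begin{equation}\label{eq:GZ}
t\mapsto\gamma(K_t)^{1/n}\quad\text{is concave on }[0,1],\qquad K_t=(1-t)K_0+tK_1 .
\end{equation}
Cordero-Erausquin and Rotem \cite{CR} extended both results to rotationally invariant log-concave measures. The proof of the log-Brunn--Minkowski conjecture in the recent preprint \cite{OAI} extends them to all even log-concave measures.

There remains the question of how much symmetry really gains, and it is open already for $\gamma$. Inequality \eqref{eq:GZ} is accurate only for sets so small that $\gamma$ looks like Lebesgue measure on them. For sets of measure $1/2$ in high dimension it is much weaker than Ehrhard's inequality \cite{Ehr}, which needs no symmetry and states that $\Phi^{-1}(\gamma(K_t))$ is concave. Here $\Phi$ is the standard normal distribution function, and $\varphi=\Phi'$.

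Our answer involves the function
\[
\eta(\rho)=\rho\,e^{(1-\rho^2)/2},
\]
an increasing and strictly concave bijection of $[0,1]$. For a convex set $K\subset\RR^n$ define $\rho(K)\in[0,1]$ by
\[
\gamma(K)^{1/n}=\eta(\rho(K)).
\]

\begin{thm}\label{thm:BM}
For all nonempty symmetric convex sets $K_0,K_1\subset\RR^n$ and all $t\in[0,1]$,
\[
\rho\big((1-t)K_0+tK_1\big)\ge(1-t)\rho(K_0)+t\rho(K_1).
\]
\end{thm}

Composing with $\eta$ gives back \eqref{eq:GZ}. In fact the theorem contains every inequality of this type. Suppose that $F$ is continuous and increasing on $[0,1]$, and that $F(\gamma(K_t)^{1/n})$ is concave for all symmetric convex sets in all dimensions. Since $\gamma(\rho\sqrt n B_2^n)^{1/n}\to\eta(\rho)$, the function $F\circ\eta$ is concave. The inequality for $F$ is then a consequence of Theorem \ref{thm:BM}.

For fixed $n$, the optimal inequality was conjectured by Livshyts \cite{Liv}. Let $G_k(r)$ be the measure of the round cylinder $rB_2^k\times\RR^{n-k}$, and put
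\[
q_k(a)=-\frac{(\log G_k)''(r)}{(\log G_k)'(r)^2},\qquad\text{where }G_k(r)=a .
\]
In differential form, her \emph{symmetric Ehrhard conjecture} says that $G(t)=\gamma(K_t)$ satisfies
\begin{equation}\label{eq:power}
(\log G)''\le-q\cdot\big((\log G)'\big)^2
\end{equation}
with $q=\min_{k\le n}q_k(G)$. For comparison, \eqref{eq:GZ} is \eqref{eq:power} with $q=1/n$. The paper \cite{Liv} proves a lower bound on $q$ that is attained by round cylinders, but this bound depends on the shape of the set and not only on its measure. We obtain the conjecture asymptotically, over the whole range of measures.

\begin{cor}\label{cor:Liv}
There is a sequence $\varepsilon_n\to0$ such that, for all smooth symmetric convex bodies $K_0,K_1\subset\RR^n$ with positive curvature, \eqref{eq:power} holds with
\[
q=(1-\varepsilon_n)\min_{1\le k\le n}q_k(G).
\]
\end{cor}

We do not prove the exact conjecture, that is, $\varepsilon_n=0$.

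Let us comment on the proof. As in \cite{KM,KL,EM,CR}, a second variation reduces Theorem \ref{thm:BM} to a spectral inequality. The new feature is that the constant in this inequality is governed by an entropy. Following \cite{CR}, we write $\nu\lc\gamma$ when $\nu$ has a log-concave density with respect to $\gamma$. We set
\[
D(\nu)=\int\log\frac{\mathrm d\nu}{\mathrm d\gamma}\dd\nu,\qquad
\dv_\gamma Y=\dv Y-\langle x,Y\rangle,\qquad
N(\rho)=n\,\frac{(1-\rho^2)^2}{1+\rho^2},
\]
and denote the Hilbert--Schmidt norm by $\|\cdot\|_2$.

\begin{thm}\label{thm:div}
Let $\nu\lc\gamma$ be an even probability measure on $\RR^n$, and define $\rho\in(0,1]$ by $\eta(\rho)=e^{-D(\nu)/n}$. Then every $C^1$ vector field $Y$ with bounded derivative satisfies
\[
\Big(\int\dv_\gamma Y\dd\nu\Big)^2\le N(\rho)\int\big(\|\nabla Y\|_2^2+|Y|^2\big)\dd\nu .
\]
\end{thm}

The constant is sharp for every $n$ and every $\rho$: equality holds when $Y(x)=x$ and $\nu$ is Gaussian with covariance $\rho^2\Id$. The key observation is that the extremal field for a given $\nu$ is \emph{monotone}, so that it can be used to transport mass. Entropy was brought into the Gardner--Zvavitch problem in a different way, through its convexity along interpolations, in \cite{AR,AL}.

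We turn to small ball estimates, which are the main application of the (B) inequality \cite{LO,KV}. Lata{\l}a and Oleszkiewicz \cite{LO} showed that a symmetric convex set with $\gamma(K)\le1/2$ and inradius $w$ satisfies $\gamma(sK)\le(2s)^{w^2/4}\gamma(K)$ for $s\in[0,1]$. They conjectured a bound $(C_\kappa s)^{\kappa w^2}$ for every $\kappa<1$ and all large $w$. Paouris and Valettas \cite{PV} later obtained estimates in terms of the variance of the norm, with non-sharp constants. The next theorem has the sharp constants.

\begin{thm}\label{thm:small}
Let $f$ be a nonzero seminorm on $\RR^n$ with $f(x)\le|x|$, and let $k=\int f^2\dd\gamma$. Then
\begin{equation}\label{eq:Laplace}
\int e^{-\lambda f^2/2}\dd\gamma\le(1+\lambda)^{-k/2}\qquad\text{for all }\lambda\ge0,
\end{equation}
and $\gamma(f\le s\sqrt k)\le\eta(s)^k$ for all $s\in[0,1]$. In particular, if $K$ is a symmetric convex set with inradius $w>0$ and $\gamma(K)\le1/2$, then
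\[
\gamma(sK)\le\eta(s)^{w^2}\le(\sqrt e\,s)^{w^2},\qquad s\in[0,1].
\]
\end{thm}

Equality holds in \eqref{eq:Laplace} for $f=(x_1^2+\dots+x_k^2)^{1/2}$. High-dimensional balls show that $\eta(s)$ cannot be lowered for any $s$.

Our last result concerns the Gaussian perimeter $\gamma^+$. Barthe \cite{Bar} asked for its minimizers under a symmetry constraint. Among all symmetric sets they are expected to be round cylinders or their complements. This is known for measures close to $0$ or $1$ \cite{BJ}, and in the plane \cite{Mil}; see also \cite{BCJ}. For small measures the minimizers are complements of strips, so these results do not identify the best \emph{convex} sets. There too round cylinders are expected \cite{Hei,Liv}. Heilman \cite{Hei} proved that, under additional conditions, an unconstrained minimizer that happens to be convex is a round cylinder. We solve the problem with convexity as a constraint, in a range of measures that does not depend on the dimension.

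\begin{thm}\label{thm:iso}
Let $n\ge3$, and let $K\subset\RR^n$ be a closed symmetric convex set with $0<\gamma(K)\le1/3$. If $\gamma(rB_2^n)=\gamma(K)$, then
\[
\gamma^+(K)\ge\gamma^+(rB_2^n),
\]
with equality only for $K=rB_2^n$.
\end{thm}

Applying this to $K\times\RR^m$ and letting $m\to\infty$, we get in every dimension
\[
\gamma^+(K)\ge\sqrt2\,\varphi\big(\Phi^{-1}(\gamma(K))\big)\qquad\text{if }\gamma(K)\le1/3 .
\]
Thus the Gaussian isoperimetric inequality improves by the optimal factor $\sqrt2$. This is the isoperimetric counterpart of the factor $2$ in the Poincar\'e inequality for even functions of \cite{CFM}. Some bound on the measure is needed, since strips beat balls when the measure is close to $1$. The value $1/3$ comes from the proof, and we leave larger measures open.

The paper is organized as follows. Theorem \ref{thm:div} is proved in Section \ref{sec:div}. In Section \ref{sec:BM} we deduce Theorem \ref{thm:BM} and Corollary \ref{cor:Liv}. Section \ref{sec:small} applies the same spectral calculus to Theorem \ref{thm:small}. Section \ref{sec:iso}, which uses geometric methods, contains the proof of Theorem \ref{thm:iso}.

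\section{A sharp divergence inequality}\label{sec:div}

Let $\mathrm d\nu=e^{-V}\mathrm dx$ be a probability measure, where $V$ is even, $\nabla V$ is Lipschitz and $\nabla^2V\succeq\Id$. The operator $L=\Delta-\langle\nabla V,\nabla\rangle$ is essentially self-adjoint on $C_c^\infty\subset L^2(\nu)$. By the Brascamp--Lieb inequality, $-L\succeq1$ on functions of mean zero. We let $L$ act on vector fields coordinatewise, so that $-Lx=\nabla V$.

As in \cite{KLe}, we use the sum $\pi$ of the spectral measures of the coordinate functions:
\[
\int\langle g(-L)x,x\rangle\dd\nu=\int g(t)\dd\pi(t).
\]
The coordinates have mean zero and gradients of length one. Hence
\begin{equation}\label{eq:pi}
\pi\text{ is supported on }[1,\infty)\qquad\text{and}\qquad\int t\dd\pi(t)=n .
\end{equation}

We also use the function $\ell(y)=\log(1+y)-y$. The derivative of $y\mapsto\ell(\sqrt y)$ is $-1/(2+2\sqrt y)$, so this function is convex and decreasing on $[0,\infty)$. The following lemma is a version of the transport argument of \cite{CE}.

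\begin{lem}\label{lem:transport}
Let $X$ be a smooth Lipschitz vector field such that $\langle X(x)-X(y),x-y\rangle\ge0$ for all $x,y$. Define $b\ge0$ by $nb^2=\int\|\nabla X\|_2^2\dd\nu$. Then for every $s\ge0$,
\[
D(\nu)\ge s\int\dv_\gamma X\dd\nu-\frac{s^2}2\int|X|^2\dd\nu+n\,\ell(sb).
\]
\end{lem}

\begin{proof}
The map $x\mapsto x+sX(x)$ is injective, and the symmetric part $S$ of $\nabla X$ is positive semi-definite. Adding an antisymmetric matrix to a positive definite one does not decrease the determinant, so $\det(\Id+s\nabla X)\ge\det(\Id+sS)$. The image of our map has Gaussian measure at most $1$. A change of variables therefore gives
\[
1\ge\int\det(\Id+sS)\,e^{-s\langle x,X\rangle-s^2|X|^2/2}\,\frac{\mathrm d\gamma}{\mathrm d\nu}\dd\nu .
\]
Take logarithms and apply Jensen's inequality. If $\sigma_1,\dots,\sigma_n\ge0$ are the eigenvalues of $S$, we obtain
\[
D(\nu)\ge\int\Big(s\dv_\gamma X-\frac{s^2}2|X|^2+\sum_{i=1}^n\ell(s\sigma_i)\Big)\dd\nu .
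\]
Since $\sum\sigma_i^2\le\|\nabla X\|_2^2$ and $\ell(\sqrt{\cdot})$ is convex and decreasing, the integral of the last sum is at least $n\ell(sb)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:div}]
We first regularize $\nu$ by running the Ornstein--Uhlenbeck semigroup for a time $\varepsilon$. The new measure is even, and it is log-concave with respect to $\gamma$ by Pr\'ekopa's theorem. Its potential is smooth, with $\Id\preceq\nabla^2V\preceq(1-e^{-2\varepsilon})^{-1}\Id$. The entropy does not increase, so neither does $N(\rho)$, and both integrals in the theorem converge as $\varepsilon\to0$. We may thus assume that $V$ is smooth and as above.

Define
\[
Z=2(1-L)^{-1}x,\qquad X=x-Z .
\]
These fields are smooth by elliptic regularity, and $(1-L)X=\nabla V-x$. Integration by parts gives, for every $C^1$ Lipschitz field $Y$,
\begin{equation}\label{eq:Riesz}
\int\dv_\gamma Y\dd\nu=\int\langle\nabla V-x,Y\rangle\dd\nu
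=\int\big(\langle\nabla X,\nabla Y\rangle+\langle X,Y\rangle\big)\dd\nu .
\end{equation}
By the Cauchy--Schwarz inequality, it is enough to prove that
\[
C:=\int\big(\|\nabla X\|_2^2+|X|^2\big)\dd\nu\le N(\rho).
\]
We may assume $C>0$.

Let us show that $X$ is monotone. Let $\xi^x_t$ solve $\mathrm d\xi_t=-\nabla V(\xi_t)\,\mathrm dt+\sqrt2\,\mathrm dB_t$ with $\xi_0^x=x$, using the same Brownian motion for all $x$. Then
\[
Z(x)=2\int_0^\infty e^{-t}\,\EE\,\xi_t^x\dd t .
\]
Since $\nabla^2V\succeq\Id$, we have $|\xi_t^x-\xi_t^y|\le e^{-t}|x-y|$. Hence $Z$ is $1$-Lipschitz, and $X=x-Z$ satisfies the hypotheses of Lemma \ref{lem:transport}.

Let $b$ be as in that lemma. Then $\int|X|^2\dd\nu=C-nb^2$, and $\int\dv_\gamma X\dd\nu=C$ by \eqref{eq:Riesz}. So for all $s\ge0$,
\begin{equation}\label{eq:D}
D(\nu)\ge\Big(s-\frac{s^2}2\Big)C+n\Big(\ell(sb)+\frac{(sb)^2}2\Big).
\end{equation}
The function $\ell(y)+y^2/2$ is increasing, so we now need a lower bound for $b$.

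We have $X=\theta(-L)x$ with $\theta(t)=\frac{t-1}{t+1}$, and $\theta$ takes values in $[0,1)$ on the support of $\pi$. Since $\frac1t=\frac{1-\theta}{1+\theta}$,
\[
nb^2=\int\theta^2\,t\dd\pi,\qquad
\int|X|^2\dd\nu=\int\psi(\theta^2)\,t\dd\pi,\qquad
\text{where }\psi(y)=y\,\frac{1-\sqrt y}{1+\sqrt y}.
\]
The function $\psi$ is concave on $[0,1]$. Indeed, $\psi'(z^2)=(1-z-z^2)/(1+z)^2$, and the derivative of this expression in $z$ is $-(3+z)/(1+z)^3$. By \eqref{eq:pi} and Jensen's inequality,
\[
C\le nb^2+n\psi(b^2)=\frac{2nb^2}{1+b}.
\]
Thus $C=2n\beta^2/(1+\beta)$ for some $0<\beta\le b<1$, and \eqref{eq:D} remains true with $\beta$ in place of $b$.

Write $\beta=\frac{1-r^2}{1+r^2}$ with $r\in(0,1)$. Then
\[
C=N(r)=n\beta(1-r^2)=n\beta^2(1+r^2).
\]
Choosing $s$ so that $s\beta=\frac1r-1$, we find
\[
\frac{D(\nu)}n\ge\Big(\frac1r-1\Big)(1-r^2)-\frac{(1-r)^2}2+\ell\Big(\frac1r-1\Big)
=-\frac{1-r^2}2-\log r=-\log\eta(r).
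\]
This means that $\rho\le r$. As $N$ is decreasing, $C=N(r)\le N(\rho)$.
\end{proof}

\section{The Brunn--Minkowski inequality}\label{sec:BM}

For a smooth convex set $K$, let $\mathbf n$ be the outer unit normal, $A\succeq0$ the second fundamental form and $H=\tr A$ the mean curvature. The Gaussian mean curvature is $H_\gamma=H-\langle x,\mathbf n\rangle$. Integrals over $\partial K$ are taken with the Gaussian density, and $\nabla_\partial$ is the tangential gradient.

We use two formulas from Kolesnikov and Milman \cite{KM}. Let $K_0,K_1$ be smooth convex bodies with positive curvature and support functions $h_0,h_1$. Fix $t$, and put $K=K_t$ and $g=(h_1-h_0)\circ\mathbf n$ on $\partial K$. The derivatives of $G(t)=\gamma(K_t)$ are
\begin{equation}\label{eq:var}
G'=\int_{\partial K}g,\qquad
G''=\int_{\partial K}\big(H_\gamma g^2-\langle A^{-1}\nabla_\partial g,\nabla_\partial g\rangle\big).
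\end{equation}
For a smooth function $u$ on $K$ with normal derivative $g$, the weighted Reilly formula reads
\begin{multline}\label{eq:Reilly}
\int_K(\dv_\gamma\nabla u)^2\dd\gamma=\int_K\big(\|\nabla^2u\|_2^2+|\nabla u|^2\big)\dd\gamma\\
+\int_{\partial K}\big(H_\gamma g^2-2\langle\nabla_\partial u,\nabla_\partial g\rangle+\langle A\nabla_\partial u,\nabla_\partial u\rangle\big).
\end{multline}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
By approximation we may assume that $K_0$ and $K_1$ are smooth bodies with positive curvature. As in \cite{KM,KL}, let $u$ solve the Neumann problem
\[
\dv_\gamma\nabla u=G'/G\ \text{ in }K,\qquad\langle\nabla u,\mathbf n\rangle=g\ \text{ on }\partial K .
\]
The compatibility condition is the first formula in \eqref{eq:var}. Completing the square, we see that the boundary integral in \eqref{eq:Reilly} is at least $G''$. Let $\nu$ be the normalized restriction of $\gamma$ to $K$. Dividing \eqref{eq:Reilly} by $G$ gives
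\[
-(\log G)''\ge\int\big(\|\nabla^2u\|_2^2+|\nabla u|^2\big)\dd\nu .
\]
Now $D(\nu)=-\log\gamma(K)$, so the number $\rho$ in Theorem \ref{thm:div} is $\rho(K)$. We apply that theorem to a compactly supported extension of $\nabla u$ and obtain
\begin{equation}\label{eq:local}
(\log G)''\le-\frac{((\log G)')^2}{N(\rho)} .
\end{equation}
Substitute $\log G=n\log\eta(\rho)$, where $\rho=\rho(K_t)\in(0,1)$. The two sides of \eqref{eq:local} become
\[
n\Big(\frac1\rho-\rho\Big)\rho''-n\Big(\frac1{\rho^2}+1\Big)(\rho')^2
\qquad\text{and}\qquad-n\Big(\frac1{\rho^2}+1\Big)(\rho')^2 .
\]
Hence $\rho''\le0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Liv}]
Write $a=G(t)=\Phi(z)=\eta(\rho)^n$. Inequality \eqref{eq:power} holds with $q=1/N(\rho)$ by \eqref{eq:local}. By Ehrhard's inequality it also holds with $q=q_\infty(a):=1+az/\varphi(z)$. So it suffices to show that
\[
\min\{q_1(a),q_n(a)\}\le(1+o(1))\max\{q_\infty(a),1/N(\rho)\}
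\]
along any sequence of pairs $(n,a)$ for which $n\to\infty$ and $a$ converges in $[0,1]$. Note that
\[
q_k(a)=1+\frac{a}{G_k'(r)}\Big(r-\frac{k-1}r\Big),\qquad\text{where }G_k(r)=a .
\]

If $a\to1$, both $q_1(a)$ and $q_\infty(a)$ are asymptotic to $1/(1-a)$.

Suppose that the limit of $a$ lies in $(0,1)$, and let $G_n(r)=a$. The central limit theorem and Stirling's formula give $r=\sqrt n+z/\sqrt2+o(1)$ and $G_n'(r)=\sqrt2\varphi(z)+o(1)$. Thus $q_n(a)=q_\infty(a)+o(1)$, and $q_\infty$ is positive and continuous on $(0,1)$.

Suppose finally that $a\to0$. Write $a=G_n(\rho_0\sqrt n)$, so that eventually $\rho_0<1$. Let $\EE$ and $\var$ refer to $\gamma$ conditioned on the ball of radius $\rho_0\sqrt n$. Differentiating the measure of the dilates of this ball, we get
\[
q_n(a)=\frac{n+\EE|x|^2-\var|x|^2}{(n-\EE|x|^2)^2}\le\frac1{N(\rho_0)} .
\]
It remains to show that $N(\rho)\le(1+o(1))N(\rho_0)$.

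Put $D=-n\log\eta(\rho)=-\log a$ and $D_0=-n\log\eta(\rho_0)$, and note that $D_0\ge n(1-\rho_0^2)^2/4$. Let $\nu$ be Gaussian with covariance $\rho_0^2\Id$. On our ball, $\mathrm d\gamma/\mathrm d\nu\le e^{-D_0}$. On the shell $n-\sqrt n\le|x|^2/\rho_0^2\le n$, whose $\nu$-measure is bounded below, $\mathrm d\gamma/\mathrm d\nu\ge e^{-D_0-\sqrt{D_0}}$. Hence
\[
D_0\le D\le D_0+\sqrt{D_0}+O(1),
\]
and $D/D_0\to1$ because $D\to\infty$. Finally, with $y=\rho^2$ one computes $\mathrm dN/\mathrm dD=2y(3+y)/(1+y)^2$, which is increasing in $y\in[0,1]$. So $N$ is a concave function of $D$ that vanishes at $D=0$, and $N(\rho)/N(\rho_0)\le D/D_0$.
\end{proof}

\section{Small ball estimates}\label{sec:small}

We follow the $L^2$ scheme of \cite{CFM}, with an $H^{-1}$ norm in place of the Poincar\'e inequality as in \cite{BK}. The spectral measure $\pi$ gives the sharp bound on this norm.

\begin{proof}[Proof of Theorem \ref{thm:small}]
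To prove \eqref{eq:Laplace} we may assume that $f$ is a norm that is smooth away from the origin. Then $F=f^2/2$ is convex and $2$-homogeneous, and $\nabla F$ is Lipschitz. Moreover,
\[
\nabla^2F\,x=\nabla F,\qquad\langle\nabla F,x\rangle=f^2,\qquad|\nabla F|\le f .
\]
For $\lambda>0$, let $\nu$ be the probability measure proportional to $e^{-\lambda F}\gamma$, and put $m=m(\lambda)=\int f^2\dd\nu$. We claim that
\begin{equation}\label{eq:varF}
\var_\nu F\le\frac m{2(1+\lambda)} .
\end{equation}

We use the notation of Section \ref{sec:div}. Here $\lambda\nabla F=(-L-1)x$, so
\[
\int(t-1)\dd\pi=\lambda m,\qquad\int(t-1)^2\dd\pi=\lambda^2\int|\nabla F|^2\dd\nu\le\lambda^2m .
\]
Thus $(t-1)\,\mathrm d\pi/(\lambda m)$ is a probability measure with mean at most $1+\lambda$. The function $1-1/t$ is concave and increasing, and therefore
\begin{equation}\label{eq:Hminus}
\int\langle(-L)^{-1}\nabla F,\nabla F\rangle\dd\nu
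=\frac1{\lambda^2}\int\Big(1-\frac1t\Big)(t-1)\dd\pi\le\frac m{1+\lambda}.
\end{equation}

Let $u\in C_c^\infty(\RR^n)$, and put $d=\int\langle\nabla F,\nabla u\rangle\dd\nu=-\int F\,Lu\dd\nu$. Three applications of the Cauchy--Schwarz inequality give
\[
d^2\le\frac m{1+\lambda}\int\|\nabla^2u\|_2^2\dd\nu,\qquad
d^2\le m\int|\nabla u|^2\dd\nu,\qquad
d^2\le m\int\langle\nabla^2F\,\nabla u,\nabla u\rangle\dd\nu .
\]
The first uses \eqref{eq:Hminus} and the fact that $\nabla F$ has mean zero. The second uses $|\nabla F|\le f$, and the third uses $\nabla F=\nabla^2F\,x$. By Bochner's formula,
\[
\int(Lu)^2\dd\nu=\int\big(\|\nabla^2u\|_2^2+|\nabla u|^2+\lambda\langle\nabla^2F\,\nabla u,\nabla u\rangle\big)\dd\nu\ge\frac{2(1+\lambda)}m\,d^2 .
\]
The functions $Lu$ are dense among the functions of mean zero in $L^2(\nu)$. Letting $-Lu$ tend to $F-\int F\dd\nu$, we obtain \eqref{eq:varF}.

Since $m'=-2\var_\nu F$, inequality \eqref{eq:varF} says that $(1+\lambda)m(\lambda)$ is nondecreasing. As $m(0)=k$,
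\[
\frac{\mathrm d}{\mathrm d\lambda}\log\int e^{-\lambda F}\dd\gamma=-\frac{m(\lambda)}2\le-\frac k{2(1+\lambda)},
\]
and \eqref{eq:Laplace} follows by integration. Markov's inequality with $1+\lambda=s^{-2}$ then gives $\gamma(f\le s\sqrt k)\le\eta(s)^k$.

For the last assertion take $f=w\|\cdot\|_K$, whose median is at least $w$. The Gaussian mean of a convex function is at least its median \cite{Kwa}, so $k\ge w^2$. Hence $\gamma(sK)\le\gamma(f\le s\sqrt k)\le\eta(s)^{w^2}$.
\end{proof}

The theorem has a consequence for every rotationally invariant random vector $\xi$ in $\RR^n$. Integrate \eqref{eq:Laplace} against $\lambda^{p/2-1}\mathrm d\lambda$ and pass to polar coordinates. For $0<p<k$ this gives
\[
\EE f(\xi)^{-p}\le\frac{\Gamma(\frac{k-p}2)\,\Gamma(\frac n2)}{\Gamma(\frac k2)\,\Gamma(\frac{n-p}2)}\;\EE|\xi|^{-p},
\]
with equality for $f=(x_1^2+\dots+x_k^2)^{1/2}$. Up to universal constants, such bounds go back to \cite{LO,KV}.

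\section{Isoperimetry}\label{sec:iso}

Fix $a\in(0,1)$. By a \emph{minimizer} we mean a set of least Gaussian perimeter among the closed symmetric convex sets of measure $a$. Minimizers exist by Blaschke's selection theorem and the lower semicontinuity of perimeter. After a rotation, each of them is the product of a compact convex body in some $\RR^k$ with $\RR^{n-k}$.

The first point is that the convexity constraint does not affect the Euler--Lagrange equation. To see this we perform one step of the scheme of \cite{ATW}, relying on the following result.

\begin{thm}[Chambolle, Goldman and Novaga \cite{CGN}; see also \cite{CMN}]\label{thm:CGN}
Let $g\in L^2(\gamma)$ be convex and let $\varepsilon>0$. The unique minimizer $u$ of
\[
\varepsilon\int|\nabla u|\dd\gamma+\frac12\int(u-g)^2\dd\gamma
\]
is convex, where the first integral is the Gaussian total variation. For every $t$, the set $\{u\le t\}$ minimizes $\varepsilon\gamma^+(E)+\int_E(g-t)\dd\gamma$ among all sets $E$ of finite Gaussian perimeter.
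\end{thm}

The second assertion is the usual consequence of the coarea formula.

\begin{lem}\label{lem:smooth}
A minimizer $K$ has smooth boundary, on which $H_\gamma$ is constant.
\end{lem}

\begin{proof}
Let $g$ be the signed distance to $\partial K$, negative inside $K$. It is even and convex, and $|\nabla g|=1$ almost everywhere, so its law under $\gamma$ has no atoms. The function $u$ of Theorem \ref{thm:CGN} is even by uniqueness. Comparison with $g$ gives $\int(u-g)^2\dd\gamma\le2\varepsilon$.

Since $u$ is convex, its law can have an atom only at $\min u$. For small $\varepsilon$ this atom has mass less than $a$. Hence some sublevel set $E=\{u\le t\}$ has measure $a$. It is symmetric and convex, so $\gamma^+(E)\ge\gamma^+(K)$. The minimality of $E$ now gives
\[
0\ge\int_Eg\dd\gamma-\int_Kg\dd\gamma=\int_{E\triangle K}|g|\dd\gamma ,
\]
and so $E=K$.

Thus $K$ minimizes $\varepsilon\gamma^+(E)+\int_E(g-t)\dd\gamma$ with no constraint. As $g=0$ on $\partial K$, the first variation gives $H_\gamma=t/\varepsilon$ in the weak sense. Locally $\partial K$ is a Lipschitz graph, so this equation is uniformly elliptic and $\partial K$ is smooth.
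\end{proof}

The next lemma is known; see Huisken \cite{Hui90} for $\lambda=0$ and Heilman \cite{Hei} for $\lambda>0$. We include a short proof, using the test functions of \cite{IM} in the plane.

\begin{lem}\label{lem:round}
If a smooth symmetric convex body in $\RR^k$ has $H_\gamma\equiv\lambda\ge0$, then $k\ge2$ and the body is a ball of radius $r\le\sqrt{k-1}$.
\end{lem}

\begin{proof}
Let $h=\langle x,\mathbf n\rangle>0$. Then $H=h+\lambda>0$, so $k\ge2$. A ball has $H_\gamma=(k-1)/r-r$, so we only need to prove roundness.

Let $k\ge3$ and $\mathcal L=\Delta_\partial-\langle x,\nabla_\partial\rangle$. Simons' identity gives
\[
\mathcal LA=(1-\|A\|_2^2)A+\lambda A^2,\qquad
\mathcal LH=(1-\|A\|_2^2)H+\lambda\|A\|_2^2 .
\]
Pair $H\mathcal LA-A\mathcal LH$ with $A/H$ and integrate by parts. This yields
\[
-\int_{\partial K}H^2\,|\nabla(A/H)|^2=\lambda\int_{\partial K}\frac{\tr A\cdot\tr A^3-(\tr A^2)^2}H\ge0,
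\]
where the last step is the Cauchy--Schwarz inequality. So $A/H$ is parallel. It is positive definite at a point farthest from the origin, hence everywhere, and all sectional curvatures are positive. Two distinct eigenspaces of a parallel symmetric tensor would give a plane of zero curvature. Thus the boundary is umbilical, and it is a sphere.

Let $k=2$, and parametrize the boundary by the angle of the normal. The radius of curvature is $R=h+h''=1/(h+\lambda)$, and we have $|x'|=R$ and $|x|^2=h^2+(h')^2$. By symmetry $hx$ has mean zero, so Wirtinger's inequality gives
\[
0\le\int_0^{2\pi}\big(|(hx)'|^2-|hx|^2\big)=\int_0^{2\pi}hR\,(hR-|x|^2)
=\int_0^{2\pi}h^3R\,(\log h)''=-\int_0^{2\pi}(h^3R)'\,\frac{h'}h .
\]
Since $h^3R=h^3/(h+\lambda)$ has positive derivative as a function of $h$, this forces $h'\equiv0$.
\end{proof}

To exclude $\lambda<0$ we need a lower bound along parallel sets. Let $W_k=G_k'(\sqrt{k-1})$ be the largest Gaussian perimeter of a centered ball in $\RR^k$. These numbers are strictly decreasing in $k$ \cite{Sto}, and $W_3=\sqrt{8/\pi}/e<0.588$. Write $K^t=\{g\le t\}$, where $g$ is again the signed distance to $\partial K$ and $t>\min g$.

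\begin{lem}\label{lem:width}
For a minimizer $K\subset\RR^n$ we have $\sup_t\gamma^+(K^t)\ge W_n$.
\end{lem}

\begin{proof}
We may remove the flat factor and assume that $K$ is compact in $\RR^k$. For $k=1$ the supremum equals $W_1$, so let $k\ge2$.

Under mean curvature flow, a smooth symmetric body $M$ with positive curvature shrinks to a round point at the origin in a finite time $T(M)$ \cite{GH,Hui84}. If $T(M)=1/2$, Huisken's monotonicity formula \cite{Hui90} gives $\gamma^+(M)\ge W_k$. The functional $T$ is monotone and $2$-homogeneous. It therefore extends continuously to all symmetric convex bodies, and the last implication extends with it.

Along the flow, the volume decreases at a rate of at least $c_k\operatorname{vol}^{1-2/k}$, by the Alexandrov--Fenchel inequality. Hence $T(M)\le C_k\operatorname{vol}(M)^{2/k}$. So $T(K^t)$ runs continuously from $0$ to $\infty$, and it equals $1/2$ for some $t$.
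\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Let $K$ be a minimizer with measure $a\le1/3$ and perimeter $P$. We have to show that $K$ is a ball. By Lemma \ref{lem:smooth}, $H_\gamma$ equals a constant $\lambda$. Put $W=W_n$. Comparison with the ball of measure $a$ shows that $P=We^{-v^2/2}$ for some $v\ge0$.

We first check that $v>0.18$. Let $m=n-1$. For $y\ge0$, the convexity of $\ell(\sqrt\cdot)$ gives
\[
G_n'(\sqrt m+y)=We^{m\ell(y/\sqrt m)-y^2/2}\le W(1+y)e^{-y-y^2/2}.
\]
Integrating, we get $G_n(\sqrt m)\ge1-W$. Since $G_n'\le W$, the ball of measure $a$ has radius $\sqrt m-y$ with $y\ge(1-W-a)/W>0.13$. On $(0,\sqrt m]$ we have $(\log G_n')''\le-2$, so $P\le We^{-y^2}$. Thus $v\ge\sqrt2\,y>0.18$.

Next we show that $\lambda\ge0$, by the Heintze--Karcher argument. Every point of $\partial K^t$ has the form $x+t\mathbf n(x)$ with $x\in\partial K$ and $\Id+tA(x)\succeq0$. At such points $\det(\Id+tA)\le e^{tH}$. By the area formula,
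\[
\gamma^+(K^t)\le Pe^{\lambda t-t^2/2}
\]
for both signs of $t$. Lemma \ref{lem:width} then gives $W\le Pe^{\lambda^2/2}$, that is, $|\lambda|\ge v$. If $\lambda\le-v$, the coarea formula yields
\[
\frac23\le1-a\le P\int_0^\infty e^{-vt-t^2/2}\dd t=W\int_v^\infty e^{-t^2/2}\dd t
<0.588\Big(\sqrt{\frac\pi2}-0.17\Big)<0.64,
\]
which is false. So $\lambda\ge v>0$. By Lemma \ref{lem:round}, $K=rB_2^k\times\RR^{n-k}$ with $r^2<k-1$.

Suppose that $k<n$. For small $\varepsilon>0$, consider the symmetric convex set
\[
K_\varepsilon=\big\{|(x_1,\dots,x_k)|\le R(x_n)\big\},\qquad R(y)=r-\varepsilon(y^2-1)+c_\varepsilon,
\]
where $c_\varepsilon=O(\varepsilon^2)$ is chosen so that $\gamma(K_\varepsilon)=a$. We have
\[
\gamma^+(K_\varepsilon)-\lambda a=\int_{\{R>0\}}\Big(G_k'(R)\sqrt{1+(R')^2}-\lambda G_k(R)\Big)\varphi(y)\dd y ,
\]
and the set $\{R\le0\}$ has exponentially small measure. At $r$, the function $G_k'-\lambda G_k$ has derivative $0$ and second derivative $-P(1+(k-1)/r^2)$. Since $\int4y^2\varphi=4$ and $\int(y^2-1)^2\varphi=2$, Taylor expansion gives
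\[
\gamma^+(K_\varepsilon)=P+\varepsilon^2P\Big(1-\frac{k-1}{r^2}\Big)+o(\varepsilon^2)<P .
\]
This contradicts minimality. Hence $k=n$ and $K$ is a ball.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} G. Aishwarya and D. Li, Entropic and functional forms of the dimensional Brunn--Minkowski inequality in Gauss space, preprint (2025).

\bibitem{AR} G. Aishwarya and L. Rotem, New Brunn--Minkowski and functional inequalities via convexity of entropy, preprint (2023).

\bibitem{ATW} F. Almgren, J. E. Taylor and L. Wang, Curvature-driven flows: a variational approach, \emph{SIAM J. Control Optim.} 31 (1993).

\bibitem{BCJ} M. Barchiesi, F. Cagnetti and V. Julin, Double-arc rearrangement and the symmetric isoperimetric problem in Gauss space, arXiv:2610.15133.

\bibitem{BJ} M. Barchiesi and V. Julin, Symmetry of minimizers of a Gaussian isoperimetric problem, \emph{Probab. Theory Related Fields} 177 (2020).

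\bibitem{Bar} F. Barthe, An isoperimetric result for the Gaussian measure and unconditional sets, \emph{Bull. London Math. Soc.} 33 (2001).

\bibitem{BK} F. Barthe and B. Klartag, Spectral gaps, symmetries and log-concave perturbations, \emph{Bull. Hellenic Math. Soc.} 64 (2020).

\bibitem{CMN} V. Caselles, M. Miranda Jr. and M. Novaga, Total variation and Cheeger sets in Gauss space, \emph{J. Funct. Anal.} 259 (2010).

\bibitem{CGN} A. Chambolle, M. Goldman and M. Novaga, Representation, relaxation and convexity for variational problems in Wiener spaces, \emph{J. Math. Pures Appl.} 99 (2013).

\bibitem{CE} D. Cordero-Erausquin, Some applications of mass transport to Gaussian-type inequalities, \emph{Arch. Ration. Mech. Anal.} 161 (2002).

\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi and B. Maurey, The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems, \emph{J. Funct. Anal.} 214 (2004).

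\bibitem{CR} D. Cordero-Erausquin and L. Rotem, Improved log-concavity for rotationally invariant measures of symmetric convex sets, \emph{Ann. Probab.} 51 (2023).

\bibitem{Ehr} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).

\bibitem{EM} A. Eskenazis and G. Moschidis, The dimensional Brunn--Minkowski inequality in Gauss space, \emph{J. Funct. Anal.} 280 (2021).

\bibitem{GH} M. Gage and R. S. Hamilton, The heat equation shrinking convex plane curves, \emph{J. Differential Geom.} 23 (1986).

\bibitem{GZ} R. J. Gardner and A. Zvavitch, Gaussian Brunn--Minkowski inequalities, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{Hei} S. Heilman, Symmetric convex sets with minimal Gaussian surface area, \emph{Amer. J. Math.} 143 (2021).

\bibitem{Hui84} G. Huisken, Flow by mean curvature of convex surfaces into spheres, \emph{J. Differential Geom.} 20 (1984).

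\bibitem{Hui90} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, \emph{J. Differential Geom.} 31 (1990).

\bibitem{IM} M. N. Ivaki and E. Milman, Uniqueness of solutions to a class of isotropic curvature problems, \emph{Adv. Math.} 435 (2023).

\bibitem{KLe} B. Klartag and J. Lehec, Bourgain's slicing problem and KLS isoperimetry up to polylog, \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{KV} B. Klartag and R. Vershynin, Small ball probability and Dvoretzky's theorem, \emph{Israel J. Math.} 157 (2007).

\bibitem{KL} A. V. Kolesnikov and G. V. Livshyts, On the Gardner--Zvavitch conjecture: symmetry in inequalities of Brunn--Minkowski type, \emph{Adv. Math.} 384 (2021).

\bibitem{KM} A. V. Kolesnikov and E. Milman, Poincar\'e and Brunn--Minkowski inequalities on the boundary of weighted Riemannian manifolds, \emph{Amer. J. Math.} 140 (2018).

\bibitem{Kwa} S. Kwapie\'n, A remark on the median and the expectation of convex functions of Gaussian vectors, in \emph{Probability in Banach Spaces 9}, Birkh\"auser, 1994.

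\bibitem{LO} R. Lata{\l}a and K. Oleszkiewicz, Small ball probability estimates in terms of width, \emph{Studia Math.} 169 (2005).

\bibitem{Liv} G. V. Livshyts, On a conjectural symmetric version of Ehrhard's inequality, \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{Mil} E. Milman, The symmetric Gaussian isoperimetric problem in the plane, arXiv:2611.12456.

\bibitem{OAI} OpenAI, The logarithmic Brunn--Minkowski conjecture, preprint (September 2026), github.com/openai/math.

\bibitem{PV} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).

\bibitem{Sto} A. Stone, A density function and the structure of singularities of the mean curvature flow, \emph{Calc. Var. Partial Differential Equations} 2 (1994).

\end{thebibliography}

\end{document}
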